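\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\title{The genus of a random gluing of polygons obeys a local limit theorem in the whole high genus range.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\eps{\varepsilon}
\def\pr{\text{P}}
\def\ex{\text{E}}
\def\cC{\mathcal C}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cT{\mathcal T}
\def\cK{\mathcal K}
\def\cV{\mathcal V}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
\maketitle
\begin{center}\small
Mathematics Subject Classifications: 05A16, 05C30, 57M15, 60C05, 60F10\\
Keywords: chord diagrams, maps, random, genus, local limit, triangulations
\end{center}

\begin{abstract}
Pair off, uniformly at random, the $2n$ sides of an arbitrary collection of polygons. We determine the probability that the outcome is a connected surface of genus $g$, with relative error $O(1/n)$, uniformly over all collections and all $g\ge\eps n$. Chmutov and Pittel treated one polygon and $g$ close to its mean. As a consequence we get the asymptotic number of high genus maps with prescribed face degrees, in particular of triangulations.
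\end{abstract}

\section{Introduction and main result}

A closed orientable surface can be assembled from polygons by pairing off their sides. Dually, the pairing is a chord diagram on several circles, one circle per polygon. Let the polygons have $\mu_1,\dots,\mu_f\ge1$ sides, with $\sum_i\mu_i=2n$. All sides are labelled, so there are $(2n-1)!!$ gluings. If the surface is connected and has genus $g$, then the corners of the polygons fall into
$$
v=n-f+2-2g
$$
vertices. We study the probability $p_{\mu,g}$ that a uniformly random gluing is connected and has genus $g$. For instance, among the $15$ gluings of a hexagon there are $5$ spheres and $10$ tori, while for two triangles these numbers are $12$ and $3$.

For $f=1$, Linial and Nowik \cite{LN} estimated the mean genus. Chmutov and Pittel \cite{CP1} then proved a Gaussian local limit theorem for $v$ close to $\ln n$, with a relative error that is a negative power of $\ln n$. Angel, Chapuy, Curien and Ray \cite{ACCR} handled $g$ and $v$ both of order $n$, and Elvey Price, Fang, Louf and Wallner \cite{EFLW} found the leading term for all $g$. The case $f=1$ is special in that an explicit generating function is available \cite{HZ}.

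For general $\mu$, sharp results have concerned $v$ of order $\ln n$; see Gamburd \cite{Ga}, Chmutov and Pittel \cite{CP2}, Budzinski, Curien and Petri \cite{BCP}, Teyssier and Th\'evenin \cite{TT}, and Gao \cite{Gao}. For $g$ and $v$ of order $n$, Budzinski and Louf \cite{BL1} counted triangulations up to a factor $e^{o(n)}$. For prescribed face degrees, in the bipartite setting, they left even this precision as a conjecture \cite{BL2}. (An extended abstract \cite{GK} announced a sharp formula for triangulations. Its polynomial factor disagrees with the one found below, and later work such as \cite{BCL} relies on \cite{BL1}.)

We give one formula for all $\mu$ and all $g\ge\eps n$. For $s,q\in[0,1)$, let $X_k$ be the random walk from $0$ whose steps are $+1,0,-1$ with probabilities $\frac{1-s}{1+q},\,s,\,\frac{(1-s)q}{1+q}$. Put
$$
\phi_k=\pr(X_k>0)-\pr(X_k<0),\qquad \rho_k=\pr(X_k=0),\qquad r=\frac{(1-s)\sqrt q}{1+q},
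$$
$$
\Lambda(s,q)=\sum_i\ln\phi_{\mu_i}-n\ln\phi_2,\qquad
M(\zeta)=1-\frac{\phi_2}{2n}\sum_i\frac{\mu_i}{\phi_{\mu_i}}\sum_{j=0}^{\mu_i-2}\rho_j\,\zeta^{\mu_i-2-j}.
$$
We will see that $\Lambda(\cdot,q)$ has a unique minimum point $s(q)$. At $s=s(q)$ define
\begin{equation}\label{def}
\lambda(q)=\Lambda,\quad
B(q)=\frac{1}{(1-q^2)\phi_2}\sqrt{\frac{2n\,M(s-2r)M(s+2r)}{\Lambda_{ss}}},\quad
L(q)=\lambda(q)+v\ln\ln\frac1q .
\end{equation}
The function $L$ has a unique minimum point $\bar q$. Let $\cC$ be the broken line from $\bar q+\delta e^{-2\pi i/3}$ through $\bar q$ to $\bar q+\delta e^{2\pi i/3}$, where $\delta=\delta(\eps)>0$ is small. Our result, Theorem \ref{main}, is that
\begin{equation}\label{result}
p_{\mu,g}=\frac{1+O(1/n)}{\pi i\,v!}\int_{\cC}B(q)e^{L(q)}\,dq
\end{equation}
uniformly for $g\ge\eps n$ and $v\ge1$, with no restriction on the polygons. The order of the error is sharp. We also evaluate the integral, both for $v=O(\ln n)$, which contains the range of \cite{CP1}, and for larger $v$.

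The plan is to show that the integral nearly solves Tutte's equation, and then to follow a Markov chain driven by that equation until one polygon is left. Checking a guess by means of a random walk is the method of \cite{EFLW}, where the recurrence is linear. Our chain is a peeling exploration, as in \cite{BCP}. The guess comes from the one-instanton formula for matrix models, used non-rigorously by David \cite{Da} and by Mari\~no, Schiappa and Weiss \cite{MSW}. For even $k$ and $s=0$, the $\phi_k$ are essentially the harmonic functions of \cite{BL2}. Uniform asymptotics of a similar kind for Weil--Petersson volumes were recently obtained in \cite{Wa} by a different argument.

Our proof does not reach $g=o(n)$, a range covered for $f=1$ by \cite{EFLW}. We conjecture that \eqref{result}, with a suitable contour, holds whenever $g\to\infty$, with relative error $O(1/g)$.

Below, $c$ and $C$ are positive constants depending only on $\eps$ and on other parameters declared fixed, and $\asymp$ means equality up to such constants.

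\section{Harer-Zagier formula and Tutte equation}

The Harer-Zagier formula \cite{HZ} states that
\begin{equation}\label{HZ}
p_{(2n),g}=\frac1{2\,v!}\,[\tau^{n+1}]\left(\ln\frac{1+\tau}{1-\tau}\right)^v .
\end{equation}
Call $(\mu,v)$ a {\it state}, and let $A(\mu,v)=(2n-1)!!\,p_{\mu,g}$. We set $A((0),1)=1$, and $A=0$ for the other states containing a $0$-gon and for $v\le0$. Write $\mu=(k,\nu)$. Considering the partner of one side of the $k$-gon gives Tutte's equation \cite{WL}:
\begin{equation}\label{tutte}
\begin{aligned}
A(\mu,v)={}&\sum_j\nu_j\,A\bigl((k+\nu_j-2,\nu\setminus\nu_j),v\bigr)+\sum_{i+l=k-2}A\bigl((i,l,\nu),v\bigr)\\
&+\sum_{i+l=k-2}\ \sum_{I\sqcup J=\nu}\ \sum_{v'+v''=v}A\bigl((i,I),v'\bigr)A\bigl((l,J),v''\bigr).
\end{aligned}
\end{equation}
We call the three kinds of terms {\it mergers}, {\it cuts} and {\it splits}. A merger keeps the genus and a cut lowers it by one; both leave $n-1$ edges. The two pieces of a split have $n'+n''=n-1$ and $g'+g''=g$.

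We need two more classical facts; see \cite{BIZ}, \cite{FG} and \cite[Chapter 3]{Ey}. Let $A_\mu(N)=\sum_vA(\mu,v)N^v$. Introduce weights $t_1,t_2,\dots$, and put $\partial_j=\partial/\partial t_j$, $\partial^\nu=\prod_j\partial_{\nu_j}$.

First, let $Q$ be the tridiagonal matrix, indexed by $i\ge0$, with $Q_{i,i+1}=1$, $Q_{ii}=S_i$, $Q_{i,i-1}=R_i$, where the formal series $S_i,R_i$ are determined by
\begin{equation}\label{string}
S_i=\sum_jjt_j(Q^{j-1})_{ii},\qquad R_i=i+\sum_jjt_j(Q^{j-1})_{i,i-1}.
\end{equation}
Then, for integers $N\ge0$,
\begin{equation}\label{diff}
A_{k,\nu}(N+1)-A_{k,\nu}(N)=\partial^\nu(Q^k)_{NN}\big|_{t=0}.
\end{equation}

Second, replacing all indices in \eqref{string} by $N$ gives the {\it planar equations}
\begin{equation}\label{planar}
S=\sum_jjt_j[z^0](z+S+R/z)^{j-1},\qquad R=N+\sum_jjt_j[z^{-1}](z+S+R/z)^{j-1}.
\end{equation}
Put $a,b=S\mp2\sqrt R$, $\Delta(\zeta)=(\zeta-a)(\zeta-b)$ and $Y(\zeta)=\zeta-\sum_jjt_j\zeta^{j-1}$. Let $\oint$ denote the coefficient of $\zeta^{-1}$ at infinity, and let $\cM$ be the polynomial part of $Y/\sqrt\Delta$. Then \eqref{planar} says that $\oint Y/\sqrt\Delta=0$ and $\oint\zeta Y/\sqrt\Delta=2N$, whence $N=\frac1{2\pi}\int_a^b\cM\sqrt{-\Delta}\,d\zeta$. Let $W_i$ be the series for which $\partial^\nu W_i|_{t=0}$ is the genus zero term of $A_{i,\nu}(N)$. Then
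\begin{equation}\label{disc}
W(\zeta):=\sum_{i\ge0}W_i\zeta^{-i-1}=\tfrac12\bigl(Y(\zeta)-\cM(\zeta)\sqrt{\Delta(\zeta)}\bigr).
\end{equation}

The system \eqref{planar} has nonnegative coefficients. So for $t\ge0$ and $N>0$ its power series solution is dominated by any nonnegative solution. The Jacobian of the right sides has eigenvalues $1-\cM(a)$ and $1-\cM(b)$. If both are less than $1$ at a nonnegative solution, then by convexity this solution is the sum of the series, and the series converge in a neighborhood of $(t,N)$.

\section{Saddle point}

Put $\xi=\ln(1/q)$ and $\tau=\frac{1-q}{1+q}=\tanh(\xi/2)$. Conditioning on the last step of the walk gives $\phi_{k+1}-\phi_k=\phi_1\rho_k$. Thus
\begin{equation}\label{basic}
\phi_0=0,\quad\phi_1=(1-s)\tau,\quad\phi_2=(1-s^2)\tau,\quad\phi_1\le\phi_2\le\dots\le1 .
\end{equation}
Each $\phi_k$ decreases in $q$. Since $|\rho_k|\le(|s|+2|r|)^k$, we have $\phi_k=1+O(e^{-ck})$ in a complex neighborhood of any compact subset of $[0,1)^2$.

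For $y=(a,b,x)$ with $a<b<x$, define $\phi_k(y)$ and $\xi(y)$ by
$$
G(\zeta):=\sum_k\phi_k(y)\zeta^{-k-1}=\frac{\sqrt{\Delta(x)}}{(\zeta-x)\sqrt{\Delta(\zeta)}},\qquad
\cosh\frac\xi2=\frac{2x-a-b}{b-a}.
$$
At $y=x\cdot(s-2r,s+2r,1)$ we have $\phi_k(y)=x^k\phi_k$, and $\xi$ keeps its meaning. Let $\ell_k=\ln\phi_k-\frac k2\ln\phi_2$, so that $\Lambda=\sum_i\ell_{\mu_i}$ and $\ell_2=0$. We use the coordinates
$$
u=\ell_1=\tfrac12\ln\frac{(1-s)\tau}{1+s},\qquad w=\ln\xi .
$$
The domain $s\ge0$ becomes the convex set $u\le\frac12\ln\tau$.

\begin{Lemma}\label{convex}
For $k\ge3$ the Hessian $H_k$ of $\ell_k$ in $(u,w)$ is positive definite on this domain.
\end{Lemma}

\begin{proof}
A common translation of $a,b,x$ fixes $\xi$ and $\phi_1(y)$, and moves $\phi_k(y)$ at the rate $k\phi_{k-1}(y)$. In our coordinates this reads
\begin{equation}\label{du}
\partial_u\ell_k=k-ke^{D},\qquad D=\ell_{k-1}-\ell_k-u .
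\end{equation}
Hence $-\partial_uH_k=ke^D(H_{k-1}-H_k+\nabla D\,\nabla D^{T})$. If $H_{k-1}\ge0$, this linear equation preserves positive definiteness of $H_k$ as $u$ decreases. By induction it suffices to consider the boundary $s=0$.

There $\phi_{2j+1}=\phi_{2j+2}=(2j+1)\binom{2j}j4^{-j}I_j$, where $I_j=\int_0^\tau(1-z^2)^jdz$. Let $k=2j+1\ge3$ and $\eta=\eta_j=\tau(1-\tau^2)^j/I_j<1$. From \eqref{du},
\begin{equation}\label{bdry}
\partial_u\ell_k=\eta,\qquad\partial_u\ell_{k+1}=0,\qquad k-\eta=2jI_{j-1}/I_j .
\end{equation}
Let a dot denote $d/dw$ along the boundary, and let $\theta=(\ln\tau)^{\textstyle\cdot}=\xi/\sinh\xi$, so $\dot\theta<0$. The last identity gives $\dot\eta=-(k-\eta)\theta d_j$, with $d_j=\eta_{j-1}-\eta_j>0$. In the basis formed by $\partial_u$ and the tangent $\partial_w+\frac\theta2\partial_u$, differentiating \eqref{du} and \eqref{bdry} yields
$$
H_k=\begin{pmatrix}(k-\eta)(1+\eta)&\dot\eta\\ \dot\eta&h\end{pmatrix},\qquad
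H_{k+1}=\begin{pmatrix}(k+1)(1-\eta)&0\\0&h+\frac12|\dot\theta|(1-\eta)\end{pmatrix},
$$
where $h=(k-\eta)(\frac12|\dot\theta|-\theta^2d_j)$. Both matrices are positive definite if
\begin{equation}\label{need}
|\dot\theta|>2\theta^2d_j(1+d_j).
\end{equation}

Now $1/\eta_j=\int_0^1e^{jZ}dz$ with $Z=\ln\frac{1-\tau^2z^2}{1-\tau^2}$. Under the probability measure proportional to $e^{jZ}dz$, $j\ge0$, the variable $Z$ has an increasing density on an interval $[0,Z_0]$. So $\ex Z^2\le Z_0\ex Z\le2(\ex Z)^2$, which says that $\eta_j$ is convex in $j$. Therefore $d_j\le d_1=(\chi-1)/(\chi+2)$, where $\chi=\cosh\xi$. As $|\dot\theta|=\theta(\xi\coth\xi-1)$, the inequality \eqref{need} follows from
$$
\frac{\sinh\xi}\xi<\chi-2d_1(1+d_1)=\frac{\chi+2}3+\frac{2(\chi-1)^3}{3(\chi+2)^2}.
$$
This holds because $\sinh\xi/\xi<(\chi+2)/3$, by comparison of Taylor coefficients.
\end{proof}

As $k\to\infty$, $\ell_k/k$ converges with its derivatives to $\ln\frac12(e^{-u}+e^u/\tau)$, whose Hessian is positive definite too. So $H_k\ge ck$ for $k\ge3$ on compact sets with $q>0$. At $q=0$ we have $e^{\ell_k}=\cosh^ku-(-\sinh u)^k$, a positive combination of at least two exponentials. So $\partial_u^2\ell_k\ge ck$ for $k\ge3$ on compact sets reaching $q=0$ as well.

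Fix $q_0<1$, and suppose that $n-f\ge\eps n$, so that $\sum_{\mu_i\ge3}\mu_i\ge2\eps n$. By \eqref{basic},
\begin{equation}\label{crude}
\Lambda(s,q)\ge(n-f)\ln\frac1{(1-s)\tau}-n\ln2,\qquad\Lambda(0,q)\le n\ln\frac1\tau .
\end{equation}
Hence for $q\le q_0$ the minimum point $s(q)$ exists, is unique, and is at most some $s_0<1$. Since $\partial_u\Lambda\ge0$ at $s=0$, we always have $\Lambda_s=0$ at $s(q)$. Also $\Lambda_{ss}\asymp n$ there. So $s(q)$ and $\lambda(q)/n$ are analytic and uniformly bounded in a fixed complex neighborhood of $[0,q_0]$. Put
$$
N(q)=q\lambda'(q),\qquad V(q)=\xi N(q)=-d\lambda/dw .
$$

Next we attach planar weights to $q$. Let $m_j$ be the number of $j$-gons, and at $s=s(q)$ set
\begin{equation}\label{point}
x^2=2n/\phi_2,\qquad y=x\cdot(s-2r,s+2r,1),\qquad t_j=m_j/\phi_j(y),\qquad N=N(q).
\end{equation}
Then $\cM(x\zeta)=M(\zeta)$. For these $t$ and $N$, the point $y$ is a critical point of
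$$
\Phi=\sum_jt_j\phi_j(y)-\tfrac12\phi_2(y)+N\xi(y),
$$
since there $\nabla\Phi=\nabla(\Lambda+N\xi)=0$. For arbitrary $t$ and $y$, differentiating $G$ and integrating by parts in $\zeta$ gives
$$
\Phi_b=\frac{\sqrt{\Delta(x)}}{(x-b)(b-a)}\left(\oint\frac{(\zeta-a)Y}{\sqrt\Delta}-2N\right),\qquad
\Phi_a+\Phi_b+\Phi_x=-\sqrt{\Delta(x)}\,\cM(x),
$$
and the same formula for $\Phi_a$ with $a,b$ exchanged. So $\Phi_a=\Phi_b=0$ is equivalent to the planar equations. Differentiating once more, we find that on their solution $a(t),b(t)$
\begin{equation}\label{second}
\Phi_{ab}=0,\qquad\Phi_{aa}\Phi_{bb}=\frac{\cM(a)\cM(b)}4,\qquad
\partial(\zeta)\,b=\frac1{\cM(b)(\zeta-b)\sqrt{\Delta(\zeta)}},
\end{equation}
and likewise for $\partial(\zeta)\,a$. Here $\partial(\zeta)=\sum_{k\ge1}\zeta^{-k-1}\partial_k$.

At the point \eqref{point} we also have $\cM(x)=0$. The polynomial $1-M$ has nonnegative coefficients and $M(1)=0$, so on $[a,b]$
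$$
\cM\ge\cM(b)=M(s+2r)-M(1)\ge\frac{\phi_2}{2n}(1-s-2r)\sum_{\mu_i\ge3}\mu_i\ge c .
$$
This has three consequences. First, $B$ and $1/B$ are analytic and bounded near $[0,q_0]$; note that $B$ is even in $r$. Second, $N\ge R\,\cM(b)\ge cnq$. Third, \eqref{disc} applies, and shows that $(2W-Y)G$ is a polynomial in $\zeta$. That is, for $k\ge1$,
\begin{equation}\label{HJ}
\phi_k(y)=\sum_jjt_j\phi_{k+j-2}(y)+2\sum_{i+l=k-2}W_i\,\phi_l(y).
\end{equation}

Using $\lambda'\asymp n$ near $q=0$, and the bound on $H_k$ elsewhere, we obtain
\begin{equation}\label{orders}
N\asymp nq,\qquad N'\asymp n,\qquad V'\asymp n\xi\qquad(0<q\le q_0).
\end{equation}
For $\xi<1$, the estimate \eqref{crude} and convexity of $\lambda$ in $w$ give $V\ge n-f-Cn/\ln(1/\xi)$. On the other hand, $\phi_k\le k\phi_1$ gives $\lambda\le(n-f)\ln(1/\tau)+\sum_i\ln\mu_i$, so $V\le n-f$. Thus $V$ increases from $0$ to $n-f$ on $(0,1)$. Applying \eqref{orders} on a slightly longer interval, we get
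\begin{equation}\label{gap}
f+V(q)\le(1-c)n\qquad(q\le q_0).
\end{equation}
Whenever $0<v<n-f$, the function $L$ therefore has a unique minimum point $\bar q$, given by $V(\bar q)=v$. If $g\ge\eps n$ and $n$ is large, then $v\le n-f-\eps n$. So $\bar q\le q_0(\eps)<1$, and
\begin{equation}\label{Nbar}
\bar N:=N(\bar q)\asymp\frac v{\ln(2n/v)},\qquad L''(\bar q)\asymp\frac{\bar N}{\bar q^{\,2}} .
\end{equation}

\section{Upper bound for $p_{\mu,g}$}

For any state define
$$
U(\mu,v;s,q)=\frac{2^nn!}{v!}\,\xi^ve^{\Lambda(s,q)},
$$
with $U=\xi$ for the state $((0),1)$. If $g\ge2$, its minimum $U(\mu,v)$ is attained at $(s(\bar q),\bar q)$.

The splits are controlled by a binomial estimate. Let $g\ge\eps n$, and evaluate every $U$ at one point $(s,q)$. Since $\phi_2\phi_i\phi_l\le\phi_k$, the product $U'U''$ for the two pieces of a split is at most $\frac1{2n}\binom v{v'}\binom{n-1}{n'}^{-1}U$. Fix $n'\le n''$ and $g'$. Then $I$ determines $i$, and $|I|+v'=n'+1-2g'$, while $f-1+v=n+1-2g$. So the sum of $U'U''$ over these splits is at most
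$$
CU\binom{n+1-2g}{n'+1-2g'}\Big/\binom{n+1}{n'+1}\le CU\sqrt{n'+1}\;\alpha^{2g'}(1-\alpha)^{2g''},\qquad\alpha=\frac{n'+1}{n+1}\le\frac12 .
$$
The last step compares both coefficients with binomial probabilities of parameter $\alpha$. Consequently
\begin{equation}\label{split}
\sum U'U''\le C\sqrt{n'+1}\;e^{-\eps n'}\Bigl(\frac{n'+1}n\Bigr)^{2\min(g',1)}U .
\end{equation}

\begin{Lemma}\label{upper}
Fix a compact set $\cK\subset[0,1)^2$ and $\eta>0$. Then $A(\mu,v)\le Ce^{\eta n}U(\mu,v;s,q)$ for all states and all $(s,q)\in\cK$ with $q>0$.
\end{Lemma}

\begin{proof}
We first prove a bound that is good only in low genus. We may assume $n\ge f-1$; put $v_0=n-f+1$. Iterating \eqref{string}, we see that for large $N$ the right side of \eqref{diff} is a sum of $T$ products, each of $v_0$ factors $N+j$ with $|j|\le2n$. Here $TN^{v_0}=\partial^\nu[z^0](z+S+R/z)^k|_{t=0}$. Comparing the coefficients of $N^{v-1}$,
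\begin{equation}\label{trees}
vA(\mu,v)\le\binom{v_0}{2g}(2n)^{2g}\,T .
\end{equation}

To bound $T$, add a hexagon to $\mu$, obtaining $\tilde\mu$ with $\tilde n-\tilde f=v_0+1$. Let $v^*=v_0+\frac12$. Take the weights \eqref{point} for $\tilde\mu$ at the minimum point of $\xi^{v^*}e^{\tilde\Lambda}$, so that $N=v^*/\xi$. They give a nonnegative solution of \eqref{planar}, at which $[z^0](z+S+R/z)^k\le x^k$. Bound one term of the series by its sum. There are at most $2\sqrt n$ different sizes, so the multiplicities $m_j$ in $\nu$ satisfy $\prod m_j!/m_j^{m_j}\le e^{-f+o(n)}$. We get
$$
TN^{v_0}\le e^{-f+o(n)}(2n)^ne^{\Lambda}/\phi_1 .
$$
Moreover $e^\Lambda\le\phi_2^2e^{\tilde\Lambda}$, $\phi_1\ge\phi_2/2$ and $N\le x^2=2\tilde n/\phi_2$. By Stirling's formula,
$$
T\le e^{o(n)}\,\frac{2^nn!}{v_0!}\,\min\,\xi^{v^*}e^{\tilde\Lambda}.
$$
Given $(s,q)\in\cK$ and $d\ge1$, bound this minimum by the value at $(s,\max(q,e^{-d}))$. By monotonicity of $\phi_k$, this change of $q$ increases $\Lambda$ by at most $n\ln\coth(d/2)$. So \eqref{trees} gives $A\le Ce^{o(n)}\frac{(2nd)^{2g}}{(2g)!}\coth^n(d/2)\,U$. In other words,
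\begin{equation}\label{low}
A\le Ce^{n\psi(g/n)+o(n)}U,\qquad\psi(z)=\inf_{d\ge1}\Bigl(2z\ln\frac{ed}z+\ln\coth\frac d2\Bigr).
\end{equation}
The function $\psi$ increases on $[0,1/2]$, and $\psi(0+)=0$.

Now fix $\eps$, and enlarge $\cK$ so that it contains the minimum points of all large states with $g\ge\eps n$. Let $\sigma_n$ be the supremum of $A/U$ over $\cK$ and over the states with $n$ edges. By \eqref{low}, $\kappa=\limsup n^{-1}\ln\sigma_n$ is finite. It suffices to show that $\kappa\le\psi(\eps)$.

Suppose not, and take $0<\beta<\min(\eps/4,\kappa-\psi(\eps))$. Then $\sigma_j\le Ce^{(\kappa+\beta)j}$ for all $j$, and there are infinitely many $n$ such that
$$
\sigma_j\le\sigma_ne^{-(\kappa-\beta)(n-j)}\qquad\text{for all }j\le n .
$$
For large such $n$, by \eqref{low}, $\sigma_n$ is attained by a state with $g\ge\eps n$ at its own minimum point. Apply \eqref{tutte} to this state, and divide by $\sigma_nU$. We use the weights \eqref{point} at $\bar q$, and write $\vartheta=e^{-(\kappa-\beta)}<1$.

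The mergers contribute at most $\vartheta\sum_jjt_j\phi_{k+j-2}(y)/\phi_k(y)$, less the term that would merge the $k$-gon with itself. The cuts contribute no more than this missing term, because $\sum_{i+l=k-2}\phi_i\phi_l\le k\phi_{2k-2}/\phi_k$ for $k\ge2$. For fixed $K$, the splits with $g'=0$ and $n'\le K$ contribute at most $(\vartheta+o(1))\,2\sum W_i\phi_l(y)/\phi_k(y)$. By \eqref{HJ} all these add up to at most $\vartheta+o(1)$.

By \eqref{split}, the other splits contribute at most $o(1)+C\sum_{n'>K}(n')^{3/2}e^{(2\beta-\eps)n'}$. For large $K$ the total is less than $1$, a contradiction.
\end{proof}

\section{Asymptotics of $p_{\mu,g}$}

From now on $g\ge\eps n$, $n$ is large, and $\cV$ is the $2\delta$-neighborhood of $[0,q_0]$. Our candidate for $A(\mu,v)$ is
$$
\Omega(\mu,v)=\frac1{\pi i\,v!}\int_{\cC}\omega_\mu(q)\,\xi^v\,dq,\qquad\omega_\mu=(2n-1)!!\,Be^{\lambda},
$$
with $\Omega=0$ for $v\le0$.

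\subsection{The integral}

Write $q=\bar qz$, $z=1+\alpha e^{\pm2\pi i/3}$. We claim that on $\cC$
\begin{equation}\label{descent}
\text{Re}\,L(q)-L(\bar q)\le-c\bar N\min(\alpha,\alpha^2).
\end{equation}
Since $\ln|1-\zeta|\le-\text{Re}\,\zeta+|\zeta|^2/2$, the left side is at most
$$
-\frac{\bar N}2\bigl(\alpha+\ln(1-\alpha+\alpha^2)\bigr)+O(\bar N\bar q\alpha^2)+\frac{\bar N|\ln z|^2}{2\ln(1/\bar q)} .
$$
As $\bar q\alpha\le\delta$, this proves the claim when $\bar q$ and $\delta$ are below a small constant. For $\bar q$ above that constant, it follows from Taylor's formula and \eqref{Nbar}, if $\delta$ is small. In particular the integrand is exponentially small at the ends of $\cC$. So translating $\cC$ by $o(1)$, or changing $\delta$, costs an exponentially small error.

Let $H$ be analytic in $\cV$, with $|H|\le1$. For $\bar N\ge1$, Laplace's method gives
\begin{equation}\label{laplace}
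\frac1{2\pi i}\int_\cC He^Ldq=\frac{e^{L(\bar q)}}{\sqrt{2\pi L''(\bar q)}}\bigl(H(\bar q)+O(1/\bar N)\bigr).
\end{equation}

For bounded $\bar N$, that is for $v=O(\ln n)$, put $\beta=\lambda'(0)\asymp n$ and $\kappa=v/\ln\beta\asymp\bar N$. Move the apex of $\cC$ to $1/\beta$ and substitute $q=\zeta/\beta$. Then
$$
He^\lambda=e^{\lambda(0)+\zeta}\bigl(H(0)+O(n^{-1}|\zeta|^2e^{|\zeta|/10})\bigr).
$$
Closing the contour on the left shows that $\int He^\lambda dq=O(e^{\lambda(0)-cn})$. So we may subtract $(\ln\beta)^v$ from $\xi^v$, and
$$
\xi^v-(\ln\beta)^v=(\ln\beta)^v\Bigl(\zeta^{-\kappa}-1+O\bigl(\kappa(1+|\zeta|)^C/\ln n\bigr)\Bigr)=(\ln\beta)^v\,O\bigl(\kappa(1+|\zeta|)^C\bigr).
$$
Hankel's formula for $1/\Gamma$, together with $1/\Gamma(\kappa)\asymp\kappa$, now yields
\begin{equation}\label{hankel}
\begin{aligned}
\frac1{2\pi i}\int_\cC He^Ldq&=\frac{e^{\lambda(0)}}\beta\bigl(H(0)+O(1/n)\bigr)\,v!\,[z^v]\frac{\beta^z}{\Gamma(z)},\\
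v!\,[z^v]\frac{\beta^z}{\Gamma(z)}&=\frac{(\ln\beta)^v}{\Gamma(\kappa)}\bigl(1+O(1/\ln n)\bigr).
\end{aligned}
\end{equation}
In this range $e^{L(\bar q)}\asymp e^{\lambda(0)}(\ln\beta)^v$. Combining \eqref{descent}--\eqref{hankel}, we have in all cases
\begin{equation}\label{size}
\Omega\asymp\frac{\bar N\,U(\mu,v)}{n^{3/2}\sqrt{1+\bar N}},\qquad
\frac1{\pi i\,v!}\int_\cC H\omega_\mu\xi^vdq=\bigl(H(\bar q)+O(n^{-1/2})\bigr)\Omega .
\end{equation}

\subsection{One polygon}

For $\mu=(2n)$ we have $\omega_\mu=(2n-1)!!\,\tau^{-n}(1-q)^{-2}(1+O(e^{-cn}))$. Write \eqref{HZ} as a Cauchy integral; by parity it is twice the integral over the right half of the contour. Take for this half the image of $\cC$ in the $\tau$-plane, continued from its ends to the imaginary axis along a circle $|\tau|=\text{const}$.

In the first quadrant $\xi=\alpha+i\beta$ with $\alpha>0$ and $0<\beta<\pi$. There
$$
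\frac{\partial\ln|\xi|}{\partial\arg\tau}=-\text{Im}\,\frac{\sinh\xi}\xi<0,
$$
because $\alpha\coth\alpha>1>\beta\cot\beta$. So the circular arcs contribute an exponentially small amount. Since $d\tau=-2\,dq/(1+q)^2$, we conclude that
\begin{equation}\label{one}
A((2n),v)=\bigl(1+O(e^{-cn})\bigr)\Omega((2n),v).
\end{equation}

\subsection{Tutte equation for $\Omega$}

Let $\cT\Omega$ be the right side of \eqref{tutte}, modified as follows. Keep only those splits whose smaller piece has $g'=0$ and $n'\le\ln^2n$. Keep the exact factor $A$ for that piece, and replace every other $A$ by $\Omega$.

\begin{Lemma}\label{approx}
$\cT\Omega=(1+O(n^{-2}))\,\Omega$, whichever polygon is taken as the $k$-gon.
\end{Lemma}

\begin{proof}
{\it Step 1: removing $v$.} By \eqref{orders}, the minimum points of all states in $\cT\Omega$ are within $o(1)$ of $\bar q$. So we may use the contour $\cC$ for all of them. Let $\cN\omega=(q\omega)'$. Integration by parts replaces $\omega\,\xi^{v-v'}/(v-v')!$ with $(\cN^{v'}\omega)\,\xi^v/v!$. If $v'\ge v$, the latter has an exponentially small integral. All errors from the ends of $\cC$ add up to $e^{-cn+O(\ln^3n)}\Omega$.

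Thus $\cT\Omega$ is, up to that error, the integral defining $\Omega$ with $\omega_\mu$ replaced by
$$
\cT\omega=\sum_j\nu_j\,\omega_{k+\nu_j-2,\nu\setminus\nu_j}+\sum\omega_{i,l,\nu}+2\sum A((i,I),v')\,\cN^{v'}\omega_{l,J}.
$$
Here terms with a $0$-gon in the index of $\omega$ are omitted. By \eqref{size}, it suffices to prove that $\cT\omega/\omega_\mu=1+O(n^{-2})$ in $\cV$.

\smallskip
{\it Step 2: a uniform expansion.} Call an expression {\it of degree} $j$ if it is multiplied by $K^j$ when each polygon of $\mu$ is repeated $K$ times, with $k$ fixed. We show that
\begin{equation}\label{E}
\cT\omega/\omega_\mu=E_0(q)+E_1(q)+O(n^{-2}),
\end{equation}
where $E_0$ and $E_1$ are analytic in $\cV$ and have degrees $0$ and $-1$.

The function $\omega_\mu$ depends on $\mu$ only through $\Xi=\sum_ie_{\mu_i}$, where
$$
e_j=\Bigl(\frac j2,\ \ln\phi_j,\ \frac j{\phi_j}\sum_{i\le j-2}\rho_i\zeta^{j-2-i}\Bigr)=\Bigl(\frac j2,0,0\Bigr)+O(e^{-cj}).
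$$
We use the supremum norm over a fixed complex neighborhood of the relevant $(s,q,\zeta)$. By the implicit function theorem, $\lambda$ and $\ln B$ are analytic in a ball of radius $cn$ around $\Xi$. They are homogeneous of degrees $1$ and $0$, and of sizes $O(n)$ and $O(1)$. Hence, for $d=\sum d_je_j$ with $1\le\|d\|\le C\ln^2n$,
\begin{equation}\label{taylor}
\frac{\omega(\Xi+d)}{\omega(\Xi)}=\prod_j\phi_j(y)^{d_j}\,\bigl(1+\gamma(d)+O(\|d\|^4n^{-2})\bigr).
\end{equation}
Here $y$ is given by \eqref{point}, and $\gamma$ is a quadratic polynomial whose coefficients are $O(1/n)$ and of degree $-1$.

For mergers and cuts, $\|d\|=O(1)$ and the product in \eqref{taylor} is $O(1/n)$. Add to the mergers the missing self-merger, which has coefficient $k$ and $d=e_{2k-2}-2e_k$. The coefficients then total $O(n)$, and the sum has the form \eqref{E}. There remain the cuts, minus the self-merger. Their leading terms have degree $-1$. Their corrections $\gamma(d)$ add up to $O(n^{-2})$ even for large $k$, because the cuts and the self-merger have
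$$
d=(-1,0,0)+O(e^{-c\min(i,l)})\qquad\text{and}\qquad d=(-1,0,0)+O(e^{-ck})
$$
respectively, so all but a bounded part of the sum cancels.

For a split, $|I|+v'=n'+1$ and $\|d\|=O(n'+1)$. Its leading value is
\begin{equation}\label{lead}
A((i,I),v')\,N(q)^{v'}\,\frac{\phi_l(y)}{\phi_k(y)\prod_{j\in I}\phi_{\nu_j}(y)} .
\end{equation}
By \eqref{orders} we can choose a real $\tilde q\ge\delta$ within $C\delta$ of $q$ such that $\tilde N=N(\tilde q)\ge|N(q)|$. Apply Lemma \ref{upper} at $(s(\tilde q),\tilde q)$ with $\eta=\delta$. It shows that \eqref{lead}, even with $N(q)$ replaced by $\tilde N$, is bounded in modulus by
\begin{equation}\label{major}
C_\delta\,e^{C\delta n'}\,\frac{n'!}{n^{n'+1}}\,\frac{V(\tilde q)^{v'}}{v'!},
\end{equation}
whichever polygons $I$ consists of. For given $n'$, the sum of \eqref{major} over $I$ and $v'$ is at most
$$
C_\delta\,e^{C\delta n'}\Bigl(\frac{f+V(\tilde q)}n\Bigr)^{n'+1}\le C_\delta\,e^{-cn'},
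$$
by \eqref{gap}, provided $\delta$ is small.

To expand the split beyond \eqref{lead}, write $\cN^{v'}\omega(q)=\partial_h^{v'}\bigl(e^h\omega(qe^h)\bigr)|_{h=0}$, and use Cauchy's formula on the circle $|h|=v'/\tilde N$. On this circle
$$
e^h\frac{\omega_{l,J}(qe^h)}{\omega_{l,J}(q)}=\exp\Bigl(hN+h\alpha_0+h^2\alpha_1+O\bigl((n'+1)^3n^{-2}\bigr)\Bigr),
$$
where $\alpha_0=O(n'+1)$ and $\alpha_1=O(n)$ have degrees $0$ and $1$. Together with \eqref{taylor}, this expresses the split as \eqref{lead}, plus a term one degree lower, plus a remainder $O((n'+1)^Cn^{-2})$ times \eqref{major}.

Finally, write the sum over $I$ with $|I|=j$ as $1/j!$ times a sum over ordered $j$-tuples of polygons of $\mu$. Use inclusion-exclusion on the coincidences among the entries, and between an entry and the $k$-gon. Tuples with one specified coincidence give a term one degree lower. There are $O(j^4f^{j-2})$ tuples with two coincidences, and by \eqref{major} they contribute $O(n^{-2})$ in total. The sums converge geometrically in $n'$, so the restriction $n'\le\ln^2n$ can be dropped. This proves \eqref{E}.

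\smallskip
{\it Step 3: $E_0=1$ and $E_1=0$.} These are identities for fixed $\mu$ and $k$, and by analyticity we may take $q\in(0,q_0)$. Repeat each polygon $1/\hbar$ times, and keep $N$ equal to $N(q)$ for the new collection. At the point \eqref{point}, $N$ and $x^2$ have order $\hbar^{-1}$, and $t_j$ has order $\hbar^{j/2-1}$. In the rescaled variables $\Phi$ is $\hbar^{-1}$ times a fixed function.

In this step an integral means its Laplace expansion at the critical point, a formal series in $\hbar$; no contour is involved. Such expansions at nondegenerate critical points are invariant under changes of variables, vanish on total derivatives, and can be computed iteratively. (They are the stationary phase expansions \cite[Section 7.7]{Ho} of compactly supported integrals with $\hbar$ imaginary.)

Let $\varrho=(b-a)/\Delta(x)$, and
$$
\Psi(t,x)=\iint\varrho\sqrt{\cM(a)\cM(b)}\;e^\Phi\,da\,db .
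$$
For a collection $\nu'$ whose multiplicities $m_j'$ differ boundedly from $m_j/\hbar$, define $\langle\Psi\rangle_{\nu'}$ as follows. When $m_j>0$, apply $\frac{m_j'!}{2\pi i}\int t_j^{-m_j'-1}dt_j$. When $m_j=0$, apply $\partial_j^{m_j'}$ at $t_j=0$. This operation acts like $\partial^{\nu'}|_{t=0}$: applying $\partial_j$ to its argument adds a $j$-gon, and multiplying by $t_j$ removes one, with a factor $m_j'$. Put $\mathcal J_{\nu'}=\int\langle\Psi\rangle_{\nu'}dx$. We evaluate it in two orders.

Integrating over $t$ first gives $\prod_j\phi_j(y)^{m_j'}$, and puts $t_j=m_j'/\phi_j(y)$ in $\cM$. We have $\varrho\,da\,db\,dx=8x\,dx\,ds\,dq/(1-q^2)$, and $\int x^{2n+1}e^{-x^2\phi_2/2}dx=2^nn!\,\phi_2^{-n-1}$, with saddle point $x^2=2n/\phi_2$. Integrating over $x$ and then over $s$, we obtain
\begin{equation}\label{J}
\mathcal J_{\nu'}=\bigl(c_0+c_1\hbar+O(\hbar^2)\bigr)\int\omega_{\nu'}(q)\,q^{-N}dq,\qquad c_0\ne0 .
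\end{equation}
The critical points are nondegenerate because $\Lambda_{ss}>0$ and $N'>0$. The first correction in each integration is smooth in $\hbar m'$, so $c_0$ and $c_1$ do not depend on the bounded shift.

Integrating over $a,b$ first gives, by \eqref{second}, $\Psi=\text{const}\cdot\Psi_0\,(1+\hbar\,c_2(t,x)+\cdots)$. Here $\Psi_0=\varrho e^\Phi$ is evaluated at $a(t),b(t)$. Let
$$
\mathcal D_k=-\partial_k+\sum_jjt_j\partial_{k+j-2}+\sum_{i+l=k-2}(\partial_i\partial_l+2W_i\partial_l),\qquad\partial_0=0 .
$$
This is the coefficient of $\zeta^{-k}$ in $(2W-Y)\partial(\zeta)+\partial(\zeta)^2$. We have $\partial(\zeta)\Phi=G$, $\Phi_x=-\sqrt{\Delta(x)}\,\cM(x)$, and $2W-Y=-\cM\sqrt\Delta$. Using \eqref{second}, we get, up to terms smaller by a factor $\hbar^2$,
$$
\frac1{\Psi_0}\sum_{k\ge1}\zeta^{-k}\mathcal D_k\Psi_0=\frac{\Phi_x}{\zeta-x}-\frac{\partial_a\ln\varrho}{\zeta-a}-\frac{\partial_b\ln\varrho}{\zeta-b}+G^2 .
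$$
Comparing principal parts at $a$, $b$ and $x$,
$$
G^2=\frac{\Delta(x)}{(\zeta-x)^2\Delta(\zeta)}=\frac{\partial_a\ln\varrho}{\zeta-a}+\frac{\partial_b\ln\varrho}{\zeta-b}+\frac{\partial_x\ln\varrho}{\zeta-x}+\frac1{(\zeta-x)^2}.
$$
Therefore $\mathcal D_k\Psi_0=\partial_x(x^{k-1}\Psi_0)+O(\hbar^{2-k/2})\Psi_0$. The factor $1+\hbar c_2+\cdots$ changes this only within the error term, so the same holds for $\Psi$.

Apply $\langle\cdot\rangle_\nu$, where $\nu$ is the new collection less one $k$-gon, and integrate over $x$. The series $W_i$ converge near our point and can be treated term by term. We find that $\mathcal J$ satisfies $\cT\mathcal J=(1+O(\hbar^2))\mathcal J$, with $\cN$ replaced by multiplication by $N$. Since $\int(\cN\omega)q^{-N}dq=N\int\omega q^{-N}dq$, the relations \eqref{J} and \eqref{E} give
$$
\int(E_0-1+\hbar E_1)\,\omega\,q^{-N}dq=O(\hbar^2)\int\omega\,q^{-N}dq .
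$$
The leading term shows that $E_0(q)=1$. This holds for every $q$, so the next term shows that $E_1(q)=0$.
\end{proof}

\subsection{The Markov chain}

Start from a state with $n_0$ edges and genus $g_0\ge\eps n_0$. We use the preceding results with $\eps/4$ in place of $\eps$. Call a state {\it inner} if $n\le n_0$, $g\ge g_0/2$ and $f\ge2$. Such a state has $n\ge2g\ge\eps n_0$.

At an inner state apply \eqref{tutte} to a smallest polygon. By Lemma \ref{upper}, \eqref{split} and \eqref{size}, the splits whose smaller piece has $n'>\eps n_0/4$ contribute $O(e^{-cn})\Omega$. In the other splits, regard the count $A$ of the smaller piece as a coefficient. The larger piece has genus at least $g_0/4$. Dividing by $\Omega$, we see that $Z=A/\Omega$ satisfies
\begin{equation}\label{chain}
Z(\mathbf m)=\sum_{\mathbf m'}\Pi(\mathbf m,\mathbf m')\,Z(\mathbf m')+O(e^{-cn}),\qquad\Pi\ge0,
\end{equation}
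where $\mathbf m$ and $\mathbf m'$ denote states.

By \eqref{size} and \eqref{Nbar}, $\Omega(\mathbf m')/\Omega(\mathbf m)\le CU(\mathbf m')/U(\mathbf m)$. Hence Lemma \ref{upper} and \eqref{split} show that, for a small constant $\theta>0$,
\begin{equation}\label{rare}
\sum_{\text{splits with $g'\ge1$ or $n'>\ln^2n$}}\Pi(\mathbf m,\mathbf m')\,e^{\theta g'}=O(n^{-2}).
\end{equation}
With Lemma \ref{approx} this gives $\sum_{\mathbf m'}\Pi(\mathbf m,\mathbf m')=1+O(n^{-2})$. Normalize $\Pi$ to a transition probability, and run the chain until it leaves the inner states. Every step lowers $n$, so there are at most $n_0$ steps. Iterating \eqref{chain},
\begin{equation}\label{end}
Z(\text{start})=\bigl(1+O(1/n_0)\bigr)\,\ex[Z(\text{end})]+O(e^{-cn_0}).
\end{equation}

It remains to rule out ending with $g<g_0/2$. Cuts occur only if $k\ge4$. In that case $\nu_j\phi_{k+\nu_j-2}/\phi_{\nu_j}\ge k\ge\sum\phi_i\phi_l$ for every $j$, because the $k$-gon is a smallest polygon. By \eqref{taylor} and \eqref{size}, a merger is then at least $0.9(f-1)$ times as likely as a cut. Take $\theta$ with $e^\theta\le1.02$, and note that
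$$
1.02\sqrt{f+1}-\sqrt f\le0.9(f-1)\bigl(\sqrt f-\sqrt{f-1}\bigr)\qquad(f\ge2).
$$
So mergers and cuts together do not increase the expectation of $\sqrt f\,e^{-\theta g}$. Splits never increase $f$, and those that lower $g$ are covered by \eqref{rare}. Thus this expectation grows by a factor at most $1+O(n^{-2})$ per step, and
$$
\pr(\text{the chain ends with }g<g_0/2)\le C\sqrt{n_0}\,e^{-\theta g_0/2}.
$$
On this event $Z\le e^{o(n_0)}$, by Lemma \ref{upper} and \eqref{size}. Otherwise the chain ends with one polygon, where $Z=1+O(e^{-cn_0})$ by \eqref{one}. So \eqref{end} gives $Z(\text{start})=1+O(1/n_0)$, which is \eqref{result}.

\subsection{The theorem}

Two special cases make the integral explicit. If all $\mu_i\ge3$, then $s(0)=0$, $\lambda(0)=0$, $\lambda'(0)=2n$ and $B(0)=1$, and we can use \eqref{hankel}.

For $2m$ triangles, put $z=(1-s)/(1+s)$. Then $e^{\ell_3}=\frac14(z\tau)^{-1/2}\bigl(3+z^2(3-2\tau^2)\bigr)$, which is minimal at $z^2=1/(3-2\tau^2)$. There $M(s-2r)M(s+2r)=z^2\tau^2$ and $\Lambda_{ss}=2n/(1-s^2)^2$. Hence
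$$
\lambda=\frac m2\ln\frac{\cosh\xi+5}{\cosh\xi-1},\qquad 2qB=\frac1{\sqrt{(\cosh\xi-1)(\cosh\xi+5)}} .
$$
The number of rooted triangulations is $p_{\mu,g}$ times $\frac{6m(6m-1)!!}{9^m(2m)!}=\frac3\pi6^mm!\,(1+O(1/m))$. Together with \eqref{laplace}, these computations complete the proof of the following theorem.

\begin{Theorem}\label{main}
Fix $\eps>0$. Uniformly over all $\mu$ with $\sum_i\mu_i=2n$ and all $g\ge\eps n$ with $v=n-f+2-2g\ge1$,
$$
p_{\mu,g}=\frac{1+O(1/n)}{\pi i\,v!}\int_{\cC}B(q)e^{L(q)}\,dq,
$$
with $B$ and $L$ defined in \eqref{def}. In particular:

\smallskip\noindent
{\rm(a)} If $v\ge\ln n$, then
$$
p_{\mu,g}=\frac{2B(\bar q)\,e^{L(\bar q)}}{v!\sqrt{2\pi L''(\bar q)}}\left(1+O\Bigl(\frac{\ln(2n/v)}v\Bigr)\right).
$$

\noindent
{\rm(b)} If all $\mu_i\ge3$ and $v\le K\ln n$ with $K$ fixed, then
$$
p_{\mu,g}=\frac{1+O(1/n)}n\,[z^v]\frac{(2n)^z}{\Gamma(z)}
=\frac{(\ln2n)^v}{n\,v!\,\Gamma(v/\ln2n)}\bigl(1+O(1/\ln n)\bigr).
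$$

\noindent
{\rm(c)} Let $g\ge\eps m$ and $v=m+2-2g\ge\ln m$. The number of rooted triangulations of genus $g$ with $2m$ faces, loops and multiple edges allowed, is
$$
\frac3\pi\cdot\frac{6^mm!\;e^{\mathcal L(\xi)}}{v!\sqrt{2\pi(\cosh\xi-1)(\cosh\xi+5)\,\mathcal L''(\xi)}}\left(1+O\Bigl(\frac{\ln(2m/v)}v\Bigr)\right),
$$
where $\mathcal L(\xi)=\frac m2\ln\frac{\cosh\xi+5}{\cosh\xi-1}+v\ln\xi$, and $\xi$ is the unique positive root of $\mathcal L'(\xi)=0$.
\end{Theorem}

The error $O(1/n)$ cannot be lowered. Take one $2j$-gon and $n-j$ bigons, with $j=n/2$. The bigons multiply $A$ by $\prod_{i=j}^{n-1}2i$. Up to an exponentially small error, they multiply $\Omega$ by $\sqrt{j/n}\,(2n-1)!!/(2j-1)!!$. So $A/\Omega=1-\frac1{8n}+O(n^{-2})$.

Finally, by part (b) and Stirling's formula, the Gaussian approximation of \cite{CP1} has relative error $o(1)$ uniformly for $|v-\ln n|=o((\ln n)^{2/3})$, and this range is the largest possible. The exponent $7/10$ stated in the arXiv version of \cite{CP1} is thus slightly too large; the argument given there yields $3/5$.

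\end{document}
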